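\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{nb}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\dist}{\mathop{\rm dist}}

\title{\textbf{On the ODE behavior at blow-up for supercritical semilinear heat equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat equation in $\R^N$, $N\ge 3$, with an exponential source, or with a Sobolev supercritical power outside a finite set of exponents. With no assumption of symmetry, monotonicity or blow-up rate, we prove that the derivatives of a solution are controlled pointwise by the solution itself; for instance, $|\nabla u|^2+|\partial_t u|\le Ce^u$. We deduce that the solution follows the associated ODE near every blow-up point, except on a closed set of codimension at least three, which is discrete when $N=3$. The blow-up set is either the whole space or a set of dimension at most $N-1$.
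\end{abstract}

\section{Introduction}

This paper deals with solutions $u:\R^N\times[0,T)\to\R$ of
\begin{equation}\label{equ}
\partial_t u=\Delta u+f(u),\qquad u(0)\in L^\infty(\R^N),
\end{equation}
bounded on $[0,T']$ for each $T'<T$, in the two model cases
\[
f(u)=e^u,\qquad\mbox{or}\qquad f(u)=u^p\ \mbox{ with } p>1 \mbox{ and } u>0.
\]
The blow-up set $S$ consists of the points $a$ such that $u$ is unbounded in every neighborhood of $(a,T)$. We measure the size of $u$ by the lifespan of the ODE $u'=f(u)$ starting from it:
\begin{equation}\label{defv}
v=F(u)=\int_u^\infty\frac{d\sigma}{f(\sigma)},\qquad\mbox{that is,}\qquad v=e^{-u}\ \mbox{ or }\ v=\frac{u^{1-p}}{p-1}.
\end{equation}
We write $\Psi=F^{-1}$, and we introduce the critical dimension
\[
\nu=2\ \mbox{ for the exponential},\qquad \nu=\frac{2(p+1)}{p-1}\ \mbox{ for the power}.
\]

For a power with $N<\nu$, which is the Sobolev subcritical range, all blow-up solutions share three properties:\\
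- blow-up is Type 1, namely $v\ge c(T-t)$ (Giga and Kohn \cite{GK87}, Giga, Matsui and Sasayama \cite{GMS});\\
- at each $a\in S$, $v(a+y\sqrt{T-t},t)/(T-t)\to1$ (Giga and Kohn \cite{GK85,GK89});\\
- $\partial_tu\sim f(u)$ wherever $u$ is large (Merle and Zaag \cite{MZ98}).

\medskip

The finer theory is built on these facts. It includes Vel\'azquez's classification of profiles \cite{V1}, his bound on the size of $S$ \cite{V2}, and the construction by Merle and Zaag \cite{MZ22} of a degenerate, cross-shaped profile at an isolated blow-up point. All these profiles are corrections to the ODE behavior. We ask to what extent that behavior still describes an \emph{arbitrary} solution when $N>\nu$.

\subsection{The supercritical range: state of the art and difficulties}

When $N>\nu$, the three properties fail. There are non-constant self-similar solutions \cite{L,ET}, Type 2 solutions \cite{HV,CMR}, and anisotropic Type 1 solutions \cite{MRS}. Quittner and Souplet \cite{QS} recently showed that the sup norm may oscillate and grow arbitrarily fast.

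Precise descriptions are available under an extra hypothesis: radial symmetry \cite{MM1,MM2,FP,So}, monotonicity in time \cite{FM}, or a Type 1 bound \cite{FII}. Without one, the classical gradient estimate bounds $\nabla u(x,t)$ only in terms of the supremum of $u$ over the whole past; see the discussion in \cite{QS}. For powers, there is also a partial regularity theory based on the weighted energy \cite{CDZ,WW}.

The exponential case, which is the solid fuel ignition model \cite{BE}, presents two more difficulties. First, the weighted energy is not bounded from below and does not obviously control its own terms. This is already an obstacle for the stationary equation, where partial regularity is due to Da Lio \cite{DL} for $N=3$ (see also \cite{DLH}) and to Fu, Wang, Wang and Wu \cite{FWWW} in higher dimensions. Second, the equation is critical in codimension two, where it has the family of Liouville bubbles \cite{BM}
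\begin{equation}\label{bubble}
U_\lambda(x)=\log\frac{8\lambda^2}{(\lambda^2+x_1^2+x_2^2)^2}.
\end{equation}
The ratio $|\nabla U_\lambda|^2e^{-U_\lambda}$ is unbounded. Any pointwise theory must therefore show that the flow cannot create these bubbles.

\subsection{Main results}

From now on, we assume that
\begin{equation}\label{cond}
N>\nu,\quad\mbox{and, in the power case,}\quad \nu\notin\mathbb N.
\end{equation}
This covers the exponential for all $N\ge3$, and every supercritical $p$ except $p=\frac{n+2}{n-2}$ with $3\le n\le N-1$. No exponent is excluded when $N=3$.

\begin{thm}[Pointwise control of the derivatives]\label{th1}
For all $\alpha\in\mathbb N^N$ and $j\in\mathbb N$, there is a constant $C$, depending only on $\alpha$, $j$, $N$, $f$, $T$ and $\|u(0)\|_{L^\infty}$, such that
\begin{equation}\label{grad}
|\partial_x^\alpha\partial_t^jv|\le C\,v^{1-j-\frac{|\alpha|}2}
\end{equation}
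at every point of $\R^N\times[\frac T2,T)$ where $u\ge1$. In particular, at such points,
\[
|\partial_tu|+|\nabla^2u|\le Cf(u),\qquad |\nabla u|^2\le Ce^u\quad(\mbox{resp. } |\nabla u|^2\le Cu^{p+1}).
\]
Moreover, $u(x,t)$ has a limit $u(x,T)\in\R\cup\{+\infty\}$ for every $x$, this limit is infinite exactly on $S$, and
\begin{equation}\label{lower}
u(x,t)\ge\Psi\big(C[T-t+\dist(x,S)^2]\big)
\end{equation}
whenever the bracket is small enough.
\end{thm}

We call $a\in S$ an \emph{ODE point} if $\partial_tu/f(u)\to1$ as $(x,t)\to(a,T)$. Let $\Sigma$ be the set of the other blow-up points, and let $d$ be the smallest integer larger than $\nu$. Thus $3\le d\le N$, with $d=3$ for the exponential. Dimension always means Hausdorff dimension.

\begin{thm}[ODE behavior outside a small set]\label{th2}$ $\\
(i) The set $\Sigma$ is closed, and $\dim\Sigma\le N-d$.\\
(ii) If $N=d$, in particular if $N=3$, then $\Sigma$ is locally finite.\\
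(iii) If $a$ is an ODE point, then, as $(x,t)\to(a,T)$,
\[
\frac{|\nabla v|^2}v+|\nabla^2v|\to0\qquad\mbox{and}\qquad v(x,t)-v(x,T)\sim T-t.
\]
In particular, blow-up is Type 1 near $a$, and $v(a+y\sqrt{T-t},t)/(T-t)\to1$ locally uniformly in $y$.
\end{thm}

\begin{thm}[Size of the blow-up set]\label{th3}
Either $S=\R^N$, or $\dim S\le N-1$.
\end{thm}

\begin{nb}
For each admissible power, the bound $N-d$ is attained. Take a bounded non-constant self-similar solution in $\R^d$ \cite{L}, and add $N-d$ dummy variables. For the exponential too, non-constant profiles appear in dimension $d=3$ \cite{ET,FP}.
\end{nb}

\begin{nb}
The restriction $\nu\notin\mathbb N$ has a reason. At the excluded exponents, a solution may concentrate an Aubin--Talenti bubble $Q$ of $\R^\nu$, and $|\nabla Q|^2/Q^{p+1}$ is unbounded. Such solutions are constructed in \cite{DMWZ} for $p=3$ and $N\ge5$. The exponential is critical in the same sense, since $\nu=2$, and yet Theorem \ref{th1} holds for it. This is the main point of the paper.
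\end{nb}

\begin{nb}
We do not describe the behavior at the points of $\Sigma$. In particular, we do not decide whether Type 2 blow-up occurs at a finite point when $N=3$. Nor do we determine which sets are blow-up sets.
\end{nb}

Several ideas come from elsewhere. For powers, the absence of concentration when $\nu\notin\mathbb N$ is in substance due to Wang and Wei \cite{WW}; we give a direct proof of the form we need. The inequality $\partial_tu\ge\delta f(u)$ goes back to Friedman and McLeod \cite{FM}. Lemma \ref{liouville} is modeled on White's convexity theorem for mean curvature flow \cite{Wh}. We also use the Federer--Almgren dimension reduction and Poon's frequency function \cite{P}.

\medskip

The paper is organized as follows:\\
- in Section \ref{secstrat}, we state a Harnack inequality and derive Theorem \ref{th1};\\
- in Section \ref{secstab}, we show that the ODE regime is locally stable;\\
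- in Sections \ref{secth2} and \ref{secth3}, we prove Theorems \ref{th2} and \ref{th3};\\
- in Section \ref{sechar}, we prove the Harnack inequality.

\section{Strategy of the proof}\label{secstrat}

\subsection{Similarity variables}

We write $P_\tau=e^{\tau\Delta}$ and $Q_r(x_0,t_0)=\bar B(x_0,r)\times[t_0-r^2,t_0]$. The function $v$ solves
\begin{equation}\label{eqv}
\partial_tv=\Delta v-q\frac{|\nabla v|^2}v-1,\qquad q=1\ \mbox{ or }\ q=\frac p{p-1}.
\end{equation}
This equation and estimate \eqref{grad} are invariant under $v\mapsto r^{-2}v(rx,r^2t)$. The word ``rescaling'' always refers to this map and to the corresponding one for $u$.

After waiting for a time at most $T/4$ and rescaling, we may assume that $T=1$ and $\|u(0)\|_{W^{1,\infty}}\le A$. It then suffices to prove \eqref{grad} where $t\ge\frac13$ and $v\le A$. Here $A$ depends only on $N$, $f$ and the original $T$ and $\|u(0)\|_{L^\infty}$. In the exponential case, $u$ is bounded from below, and we take $A$ so large that $v\le A$ everywhere.

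Consider a center $z=(a,b)$ with $0<b\le1$. The function $t\mapsto P_{b-t}u(t)(a)$ has derivative $P_{b-t}f(u(t))(a)$. By Jensen's inequality, it is a supersolution of the ODE, and it is finite for $t<b$. Hence
\begin{equation}\label{jensen}
P_\tau u(b-\tau)(a)\le\Psi(\tau),\qquad\mbox{and}\qquad P_\tau u(b-\tau)(a)\le u(a,b)\ \mbox{ if }b<1.
\end{equation}
Following \cite{GK85}, we define $w=w_z$ for $s\ge-\log b$ by
\[
F(w(y,s))=\tau^{-1}v(a+y\sqrt\tau,b-\tau),\qquad \tau=e^{-s}.
\]
In other words, $w=u+\log\tau$ or $w=\tau^{1/(p-1)}u$. Then
\begin{equation}\label{eqw}
\partial_sw=\q Aw+\Phi'(w),\qquad \q A=\Delta-\tfrac12y\cdot\nabla,
\end{equation}
with $\Phi(w)=e^w-w$ or $\Phi(w)=\frac{w^{p+1}}{p+1}-\frac{w^2}{2(p-1)}$. Let $\rho=(4\pi)^{-N/2}e^{-|y|^2/4}$ and
\[
E_z(s)=\int\Big(\frac12|\nabla w|^2-\Phi(w)\Big)\rho\,dy,\qquad D_z(s)=\int(\partial_sw)^2\rho\,dy.
\]
We have $E_z'=-D_z$. Evaluating $E_z$ at $t=0$, we find $E_0=E_0(A)>0$ such that
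\begin{equation}\label{E0}
E_z(s)\le E_0\quad\mbox{for all $z$ and all $s\ge-\log b$}.
\end{equation}
When $b=1$, we write $w_a$, $E_a$ and $D_a$.

\subsection{The Harnack inequality and the proof of Theorem \ref{th1}}

The next two statements are proved in Section \ref{sechar}. Their constants depend only on $N$, $f$ and $A$.

\begin{lem}[Morrey bound]\label{morrey}
For all $z$ and $s\ge-\log b$, $\displaystyle\int_s^{s+1}\!\!\int F(w_z)^{-\nu/2}\rho\,dy\,ds'\le C$. In the power case, $E_z\ge0$.
\end{lem}

\begin{prop}[Harnack inequality]\label{harnack}
There are $\epsilon>0$ and $C>0$ such that the following holds. If $z_0\in\R^N\times[\frac13,1)$, $v(z_0)\le A$ and $r^2=\epsilon v(z_0)$, then
\[
C^{-1}v(z_0)\le v\le Cv(z_0)\quad\mbox{in }Q_r(z_0).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th1}]
Rescale $Q_r(z_0)$ to unit size. By Proposition \ref{harnack}, the rescaled $u$ takes its values in a fixed compact subset of $\R$ (resp. of $(0,\infty)$). Interior parabolic estimates give \eqref{grad}.

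It follows that, for $t\ge\frac13$, the function $\min(v,A)$ is Lipschitz in $t$ and its square root is Lipschitz in $x$. It therefore extends continuously to $t=1$, where it vanishes exactly on $S$. This gives \eqref{lower}. Outside $S$, the limit $u(x,1)$ exists by parabolic regularity.
\end{proof}

We record two consequences.

\medskip

\textbf{Compactness.} Let $r_n\to0$, $t_n\in[\frac12,1]$ and $v(x_n,t_n)\le Cr_n^2$. Along a subsequence, the rescalings
\begin{equation}\label{resc}
V_n(x,t)=r_n^{-2}v(x_n+r_nx,t_n+r_n^2t)
\end{equation}
converge locally uniformly on $\R^N\times(-\infty,0]$ to some $V\ge0$, and $\sqrt V$ is Lipschitz in $x$. On $\{V>0\}$, the convergence is smooth, and $V$ satisfies \eqref{eqv} and \eqref{grad}.

\medskip

\textbf{Finite dissipation.} We have
\begin{equation}\label{dissip}
\int_1^\infty D_a(s)\,ds\le C\quad\mbox{for all }a\in S.
\end{equation}
For powers, this follows from $0\le E_a\le E_0$. For the exponential, the Lipschitz bounds give $w_a\ge-\log[C(1+|y|^2)]$ for $s\ge1$. By Lemma \ref{morrey}, $E_a(s)\ge\int_s^{s+1}\int(w_a-e^{w_a})\rho\ge-C$.

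\section{Stability of the ODE regime}\label{secstab}

The condition we propagate is $\partial_tv\le-\frac12$, that is, $\partial_tu\ge\frac12f(u)$.

\begin{lem}[A Liouville theorem]\label{liouville}
Let $V>0$ satisfy \eqref{eqv}, \eqref{grad} and $\partial_tV\le-\frac12$ on $\R^N\times(-\infty,0)$. Then $V=c-t$ for some constant $c$.
\end{lem}

\begin{proof}
Let $U=\Psi(V)$, let $e$ be a unit vector, and set $k=\partial_e^2U/\partial_tU$. This quotient is scale invariant, and it is bounded by \eqref{grad}. Differentiating \eqref{equ}, we obtain
\begin{equation}\label{eqk}
\partial_tk-\Delta k-2\nabla(\log\partial_tU)\cdot\nabla k=\frac{f''(U)(\partial_eU)^2}{\partial_tU}\ge0.
\end{equation}
Assume that $k_0=\inf k<0$. Take points $z_n$ with $k(z_n)\to k_0$, and rescale around $z_n$ so that the value of $V$ there becomes $1$. By \eqref{grad}, a subsequence converges smoothly on a small cylinder $Q_c(0)$. For the limit, $k\ge k_0=k(0)$, so $k\equiv k_0$ by the strong maximum principle. Then \eqref{eqk} gives $\partial_eU\equiv0$, whence $k_0=0$, a contradiction.

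Thus $U(\cdot,t)$ is convex. It is bounded from above, because $V\ge-t/2$. It is therefore constant in space.
\end{proof}

\begin{cor}\label{corode}
Assume that $\partial_tv\le-\frac12$ in $B(a,2r)\times[1-r^2,1)$. Then
\[
|\partial_tv+1|+|\nabla v|^2/v+|\nabla^2v|\to0\quad\mbox{as }v\to0,\quad\mbox{uniformly in }B(a,r)\times[1-r^2,1).
\]
\end{cor}

\begin{proof}
Take $(x_n,t_n)$ in this set with $r_n^2=v(x_n,t_n)\to0$; then $t_n\to1$. Any limit of \eqref{resc} satisfies $V\ge-t/2$, $\partial_tV\le-\frac12$ and $V(0,0)=1$. By Lemma \ref{liouville}, $V=1-t$. We conclude by the smooth convergence at $(0,0)$.
\end{proof}

Hence $a\in S$ is an ODE point if and only if $\partial_tv\le-\frac12$ near $(a,1)$. We now show that this can be checked before the blow-up time, on a single scale.

\begin{prop}[Trapping in the ODE regime]\label{trap}
There is $\epsilon>0$ such that the following holds for all $a\in\R^N$ and $0<\tau\le\epsilon$. If
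\begin{equation}\label{hyptrap}
\partial_tv\le-\tfrac34\ \mbox{ and }\ \tfrac34\le\frac v{1-t}\le2\quad\mbox{on }\bar B(a,\epsilon^{-1}\sqrt\tau)\times[1-\tau,1-\epsilon\tau],
\end{equation}
then $\partial_tv\le-\frac12$ on $B(a,\sqrt\tau)\times[1-\tau,1)$.
\end{prop}

\begin{proof}
Assume that this fails for some $\epsilon_n\to0$, $a_n$ and $\tau_n$. Let $K_n=\epsilon_n^{-1}-1$, and consider the shrinking region
\[
\q R_n=\{1-\tau_n\le t<1,\ |x-a_n|\le\sqrt{\tau_n}+K_n\sqrt{1-t}\}.
\]
Let $(x_n,t_n)\in\q R_n$ be a point with the smallest time at which
\begin{equation}\label{exit}
\partial_tv=-\tfrac12\qquad\mbox{or}\qquad v=\tfrac12(1-t).
\end{equation}
By \eqref{hyptrap}, $t_n>1-\epsilon_n\tau_n$. Since $v(x_n,\cdot)$ decreases on $[1-\tau_n,t_n]$,
\[
r_n^2:=v(x_n,t_n)\le2\epsilon_n\tau_n,\qquad\mbox{and}\qquad\theta_n:=(1-t_n)/r_n^2\le2.
\]
In the variables of \eqref{resc}, the region $\q R_n$ contains
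\[
\Big\{-\frac{1-\epsilon_n}{2\epsilon_n}\le t\le0,\ \ |x|\le K_n\big(\sqrt{\theta_n-t}-\sqrt{\theta_n}\big)\Big\}.
\]
These sets exhaust $\R^N\times(-\infty,0)$. A limit $V$ therefore satisfies $V\ge-t/2$, $\partial_tV\le-\frac12$ and $V(0,0)=1$. By Lemma \ref{liouville}, $V=1-t$. In particular, $\partial_tv(x_n,t_n)\to-1$.

For large $n$, the second case in \eqref{exit} must then occur, so $\theta_n=2$. Let $U_n=\Psi(V_n)$. By \eqref{jensen} with center $(x_n,1)$, we have $P_2U_n(0)(0)\le\Psi(2)$. On the other hand, $U_n(\cdot,0)\to\Psi(1)$ pointwise. Moreover, $U_n>0$ in the power case, and $U_n(x,0)\ge-2\log(1+C|x|)$ in the exponential case. Fatou's lemma gives $\Psi(1)\le\Psi(2)$, which is false.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{secth2}

Item (iii) and the fact that $\Sigma$ is closed follow from Corollary \ref{corode}. It remains to bound the size of $\Sigma$.

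\subsection{Self-similar limits}

\begin{lem}\label{selfsim}
Let $a_n\in S$, $r_n\to0$ and $s_n=-2\log r_n$. Let $V$ be the limit of \eqref{resc} with $(x_n,t_n)=(a_n,1)$. Assume that
\begin{equation}\label{smallD}
\int_{s_n-R}^{s_n+R}D_{a_n}\,ds\to0\quad\mbox{for every }R>0.
\end{equation}
(i) There is a function $\mathsf V$ such that $V(x,t)=(-t)\mathsf V(x/\sqrt{-t})$ for $t<0$.\\
(ii) If $V$ is invariant under translations along a subspace of dimension $N-d+1$, then $a_n$ is an ODE point for large $n$.
\end{lem}

\begin{proof}
(i) The functions $F(w_{a_n})(y,s_n+s)$ converge locally uniformly to $e^sV(ye^{-s/2},-e^{-s})$. In particular, $1/f(w_{a_n})$ is locally bounded. By \eqref{smallD}, $\partial_sF(w_{a_n})=-\partial_sw_{a_n}/f(w_{a_n})$ tends to $0$ in $L^2_{loc}$. The limit is thus independent of $s$.

(ii) We view $\mathsf V$ as a function on $\R^\ell$, with $\ell=d-1\le\nu$. By Lemma \ref{morrey} and Fatou's lemma,
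\[
\int_{-1}^{-1/e}\int_{B(x_0,1)}V^{-\nu/2}dx\,dt\le C\quad\mbox{for all }x_0\in\R^N.
\]
The set $\{(y\sqrt{-t},t):|y-y_0|<1,\ -1<t<-1/e\}$ is covered by $C(1+|y_0|)$ such cylinders. Since $\sqrt{\mathsf V}$ is Lipschitz, we obtain
\[
\int_{\{y\in\R^\ell,\,|y|<1\}}\frac{dy}{\big(\sqrt{\mathsf V(y_0)}+C|y|\big)^\nu}\le C(1+|y_0|).
\]
As $\ell\le\nu$, this forces $\mathsf V(y_0)\ge e^{-C(1+|y_0|)}$. We also have $\mathsf V(y)\le C(1+|y|^2)$. Hence $W=\Psi(\mathsf V)$ is a smooth stationary solution of \eqref{eqw} on $\R^\ell$. By \eqref{grad}, $W$ and its derivatives grow at most exponentially. This justifies the integrations by parts leading to the Pohozaev identity
\begin{equation}\label{poho}
\int|y|^2|\nabla W|^2\rho=2(\ell-\nu)\int|\nabla W|^2\rho.
\end{equation}
For powers, this is the identity of Giga and Kohn \cite{GK85}, obtained by testing the equation with $W\rho$, $|y|^2W\rho$ and $(y\cdot\nabla W)\rho$. For the exponential, let $h=\frac{|y|^2}2-\ell$, so that $\q Ah=-h$ and $\int h\rho=0$. Testing with $h\rho$ gives $\int(e^W-W)h\rho=0$. Testing with $(y\cdot\nabla W)\rho$ gives
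\[
\Big(\frac\ell2-1\Big)\int|\nabla W|^2\rho-\frac14\int|y|^2|\nabla W|^2\rho+\int(e^W-W)h\rho=0,
\]
and \eqref{poho} follows.

Since $\ell\le\nu$, $W$ is constant, and $V=-t$. The convergence is then smooth on $\{t<0\}$. So \eqref{hyptrap} holds with $a=a_n$ and $\tau=r_n^2$ for large $n$, and Proposition \ref{trap} applies.
\end{proof}

\subsection{The dimension of $\Sigma$}

The following covering lemma will also serve in Section \ref{secth3}.

\begin{lem}\label{cover}
Let $\ell\in\mathbb N$ and $Y\subset\R^N$ with $\dim Y>\ell$. Assume that $Y=\bigcup_{j\ge1}Y_{\eta,j}$ for each $\eta>0$. Then there are $\eta_n\to0$, $j_n\ge1$, $r_n\le\eta_ne^{-j_n/2}$ and $a_n^0,\dots,a_n^{\ell+1}\in Y_{\eta_n,j_n}$ such that the vectors $(a_n^i-a_n^0)/r_n$, $1\le i\le\ell+1$, have linearly independent limits.
\end{lem}

\begin{proof}
Fix $\delta\in(0,\frac18)$. Suppose that, for all $a\in Y_{\eta,j}$ and $r\le\eta e^{-j/2}$, the set $Y_{\eta,j}\cap B(a,r)$ lies within $\delta r$ of an $\ell$-plane through $a$. It is then covered by $C(N)\delta^{-\ell}$ balls of radius $4\delta r$ centered in $Y_{\eta,j}$. By iteration,
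\[
\dim Y_{\eta,j}\le\frac{\log(C(N)\delta^{-\ell})}{|\log(4\delta)|}.
\]
We choose $\delta$ so that the right-hand side is less than $\dim Y$. For each $\eta$, the property then fails for some $j$, $a$ and $r$. Starting from $a^0=a$, we can pick $\ell+1$ points of $Y_{\eta,j}\cap B(a,r)$, each at distance at least $\delta r$ from the affine span of the previous ones. We let $\eta\to0$ and extract a subsequence.
\end{proof}

\begin{proof}[Proof of item (i)]
Assume that $\dim\Sigma>N-d$. Thanks to \eqref{dissip}, Lemma \ref{cover} applies with
\[
Y=\Sigma,\qquad \ell=N-d,\qquad Y_{\eta,j}=\Big\{a\in\Sigma:\int_j^\infty D_a\le\eta\Big\}.
\]
Each sequence $(a_n^i)_n$ satisfies \eqref{smallD}. Let $V$ be the limit of the rescalings around $a_n^0$, and let $e^i=\lim(a_n^i-a_n^0)/r_n$. By item (i) of Lemma \ref{selfsim},
\[
V(x,t)=(-t)\mathsf V_0\Big(\frac x{\sqrt{-t}}\Big)=(-t)\mathsf V_i\Big(\frac{x-e^i}{\sqrt{-t}}\Big).
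\]
Thus $\mathsf V_0(y+\lambda e^i)=\mathsf V_i(y)$ for all $\lambda>0$, and $V$ is invariant along each of the $N-d+1$ vectors $e^i$. By item (ii) of that lemma, $a_n^0$ is an ODE point for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of item (ii)]
Let $N=d$, and assume that $a_n\in\Sigma$ converges to $a$, with $\varrho_n=|a_n-a|>0$. We may assume that $(a_n-a)/\varrho_n\to e$, and that the rescalings around $(a,1)$ at scale $\varrho_n$ converge to some $V$. This limit is self-similar, by \eqref{dissip} and Lemma \ref{selfsim}.

Fix $j\ge1$, and consider $j$ consecutive intervals of length $2j$ starting at $s=2j-2\log\varrho_n$. By \eqref{dissip}, the integral of $D_{a_n}$ over one of them is at most $C/j$. Along a subsequence, the midpoint of that interval is $-2\log(\vartheta_j\varrho_n)$, where $\vartheta_j\le e^{-j}$ does not depend on $n$. As $n\to\infty$, the rescalings around $(a_n,1)$ at scale $\vartheta_j\varrho_n$ converge to
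\[
V^j(x,t)=\vartheta_j^{-2}V(e+\vartheta_jx,\vartheta_j^2t).
\]
For $h\in\R$ and $\lambda=1+h\vartheta_j>0$, the self-similarity of $V$ reads $V^j(\lambda x+he,\lambda^2t)=\lambda^2V^j(x,t)$. Any limit of $V^j$ as $j\to\infty$ is therefore invariant along $e$. A diagonal sequence satisfies all the hypotheses of Lemma \ref{selfsim}, which contradicts $a_n\in\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{secth3}

Let $\phi=v-(1-t)$, so that $S=\{\phi(\cdot,1)=0\}$. We study the order of vanishing of $\phi$ near an ODE point $a_0$, in three steps. In this section, $\|\cdot\|$ is the $L^2_\rho$ norm.

Take $r$ so small that, in $B(a_0,6r)$ and for $t$ near $1$, we have $\partial_tv\le-\frac12$, $v\le A$ and $|\phi|\le1$. Then $v\ge(1-t)/2$ there. By Corollary \ref{corode} and \eqref{grad}, $\sqrt{1-t}\,|\nabla v|/v\to0$ uniformly on $B(a_0,3r)$ as $t\to1$. Let $\zeta$ be a cut-off supported in $B(a_0,3r)$ and equal to $1$ on $B(a_0,2r)$. For $a\in B(a_0,r)$, we set
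\[
\varphi(y,s)=\varphi_a(y,s)=(\zeta\phi)(a+ye^{-s/2},1-e^{-s}).
\]
By \eqref{eqv}, for large $s$ and uniformly in $a$,
\[
\partial_s\varphi=\q A\varphi+\q G,\qquad\q G=\beta\cdot\nabla\varphi+\q R,\qquad\|\beta(s)\|_{L^\infty}\to0,\qquad\|\q R(s)\|^2\le e^{-2ce^s}.
\]
Here $\beta=-qe^{-s/2}\nabla_xv/v$ on the support of $\zeta$ and $\beta=0$ elsewhere, while $\q R$ is bounded and supported in $\{|y|\ge re^{s/2}\}$. As long as $\varphi\not\equiv0$, we define
\[
\q H=-\log\|\varphi\|^2\ge0,\quad\q N=\frac{\|\nabla\varphi\|^2}{\|\varphi\|^2},\quad\q D=\frac{\|(\q A+\q N)\varphi\|^2}{\|\varphi\|^2},\quad\Gamma=\frac{\|\q G\|^2}{\|\varphi\|^2}.
\]
The operator $-\q A$ is self-adjoint, and its eigenfunctions for the eigenvalue $k/2$ are the Hermite polynomials of degree $k$. Hence $\q D\ge\dist(\q N,\frac12\mathbb N)^2$. A direct computation gives
\begin{equation}\label{freq}
|\q H'-2\q N|\le2\sqrt\Gamma,\qquad\q N'\le-\q D+\Gamma.
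\end{equation}
Whenever $\q H\le ce^s$, we have
\begin{equation}\label{Gam}
\Gamma\le2\|\beta\|_{L^\infty}^2\q N+2e^{-ce^s}.
\end{equation}
So there is $s_0$ such that, if $s\ge s_0$ and $\q H\le ce^s$,
\begin{equation}\label{rough}
\q N-1\le\q H'\le3\q N+1,\qquad\q N'\le(\q N+1)/100.
\end{equation}

\textbf{Step 1: A dichotomy.} We call $a$ \emph{flat} if there are $r',c'>0$ such that $\|\phi(t)\|_{L^2(B(a,r'))}\le e^{-c'/(1-t)}$ for $t$ near $1$. Flat points form an open subset of $S$. At a flat point of $B(a_0,r)$, we have $\q H\ge c''e^s$ for some $c''>0$ and all large $s$.

Let $X=\q H+8(\q N+1)$, with $X=\q H=\infty$ when $\varphi\equiv0$. There are two cases.\\
- Either $X(s_1)<ce^{s_1}$ for some $s_1\ge s_0$. This condition is open with respect to $a$. By \eqref{rough}, $X'\le X/2$ from $s_1$ on. Hence
\begin{equation}\label{X}
X\le Ce^{s/2},
\end{equation}
and $a$ is not flat.\\
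- Or $X\ge ce^s$ for all $s\ge s_0$. For large $s$, \eqref{rough} then gives $\q H'\ge ce^s/20$ whenever $\q H\le ce^s/2$. So $\q H\ge ce^s/20-C$. Since $\rho\ge C^{-1}e^{-r'^2e^s/4}$ on $\{|y|\le r'e^{s/2}\}$, taking $r'$ small shows that $a$ is flat.

The flat points thus form an open and closed subset of $\R^N\setminus\Sigma$. This set is connected and dense, because $\Sigma$ is closed and $\dim\Sigma\le N-3$. Therefore either $S=\R^N$, or no ODE point is flat. We assume the latter, so that \eqref{X} holds for every $a\in S\cap B(a_0,r)$.

\medskip

\textbf{Step 2: The order of vanishing is finite.} By \eqref{freq} and \eqref{Gam}, for large $s$, $\q N$ decreases at a definite rate on any given compact set disjoint from $\frac12\mathbb N$. So either $\q N\to k/2$ for some $k\in\mathbb N$, or $\q N\to\infty$.

Assume that $\q N\to\infty$. Then $\q H'\ge\q N/2$ for large $s$, and $\q H/s\to\infty$. By \eqref{X}, $\zeta=1$ on the ball $B=\{|y|\le\sqrt{\q H}+1\}$, and
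\[
\int_B|\nabla\varphi|^2dy\le Ce^{(\sqrt{\q H}+1)^2/4}\q Ne^{-\q H}\le e^{-\q H/2}.
\]
On $B$, $\nabla^2\varphi$ is bounded by \eqref{grad}, and $|\beta|\le Ce^s|\nabla\varphi|$. By interpolation,
\[
|\beta|\le Ce^{s-\q H/(2N+4)}\le e^{-s}\quad\mbox{for }|y|\le\sqrt{\q H}.
\]
For larger $y$, we use the standard bounds
\[
\big\||y|\nabla\varphi\big\|^2\le C(\|\nabla^2\varphi\|^2+\|\nabla\varphi\|^2)\le C\|\q A\varphi\|^2=C(\q D+\q N^2)\|\varphi\|^2.
\]
Together, they give $\Gamma\le o(1)(\q D+\q N^2)/\q H+Ce^{-s}$, hence
\begin{equation}\label{N2}
\q N'\le-\tfrac12\q D+o(1)\,\q N^2/\q H+Ce^{-s}.
\end{equation}
It follows that $(\log\q N)'\le\frac14(\log\q H)'+Ce^{-s}$, so that $\q N\le C\q H^{1/4}$. Then \eqref{N2} becomes $\q N'\le-\frac12\dist(\q N,\frac12\mathbb N)^2+o(1)$. For large $s$, $\q N$ cannot increase through any value in $\frac14+\frac12\mathbb N$, a contradiction.

Thus $\q N\to k/2$ for some $k=k(a)$. By \eqref{freq} and \eqref{Gam}, $\int_s^{s+1}\q D\to0$ and $\q H'\to k$. By \eqref{lower}, $|\varphi|\le Ce^{-s}(1+|y|^2)$, and so $k\ge2$.

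\medskip

\textbf{Step 3: Conclusion.} Fix $k\ge2$, and let $Y=\{a\in S\cap B(a_0,r):k(a)=k\}$. Assume that $\dim Y>N-1$. We apply Lemma \ref{cover} with $\ell=N-1$ and
\[
Y_{\eta,j}=\Big\{a\in Y:\ \Big|\q N_a(s)-\frac k2\Big|+\int_s^{s+1}\q D_a\le\eta\ \mbox{ for all }s\ge s_0+j\Big\}.
\]
Choose $s_n\in[-2\log r_n,1-2\log r_n]$ such that $\q D_{a_n^i}(s_n)\le(N+1)\eta_n$ for all $i$. Along a subsequence, the normalized functions $\varphi_{a_n^i}(s_n)/\|\varphi_{a_n^i}(s_n)\|$ converge in $L^2_\rho$ to nonzero polynomials $H_i\in\ker(\q A+\frac k2)$.

The functions $\varphi_{a_n^i}(s_n)$ are translates of each other. So $H_0(\cdot+e^i)$ is a multiple of $H_i$, where $e^i=\lim e^{s_n/2}(a_n^i-a_n^0)$, and $e^1,\dots,e^N$ are linearly independent. The difference $H_0(\cdot+e^i)-H_0$ belongs to $\ker(\q A+\frac k2)$ and has degree less than $k$, so it vanishes. Hence $H_0$ is constant, which contradicts $k\ge2$.

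The set $S\setminus\Sigma$ is a countable union of such sets $Y$, and $\dim\Sigma\le N-3$. Theorem \ref{th3} follows.\qed

\section{Proof of the Harnack inequality}\label{sechar}

We now prove Lemma \ref{morrey} and Proposition \ref{harnack}, using only \eqref{jensen}, \eqref{eqw} and the energy identity with the bound \eqref{E0}.

\subsection{The exponential case}

For a center $z$ and $w=w_z$, we introduce
\begin{gather*}
m=\int w\rho,\qquad M=1-m,\qquad I=\int e^w\rho,\qquad H=\int we^w\rho,\\
G=\int|\nabla w|^2\rho,\qquad Y=\int(w-m)^2\rho.
\end{gather*}
By \eqref{jensen}, $M\ge1$. We will show that when $M$ is large, $e^w$ carries almost no mass at all later times.

The bubble \eqref{bubble} shows why this is plausible. At scale $\sqrt\tau=\lambda e^L$, it has $I\approx2$, $M\approx2L$ and $G\approx8L$. Its energy $\frac12G+m-I$ is close to $2L$, which \eqref{E0} forbids for large $L$. The steps below turn this margin into an estimate for general solutions.

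\medskip

\textbf{Step 1: Proof of Lemma \ref{morrey}.} From \eqref{eqw},
\[
M'=1-I,\qquad\tfrac12Y'=-G+H+(M-1)I.
\]
By \eqref{E0} and the Gaussian Poincar\'e inequality,
\begin{equation}\label{YG}
Y\le2G\le4(E_0+M+I).
\end{equation}
Jensen's inequality gives $H\ge I\log I\ge3I-e^2$. With $C_0=2E_0+e^2$, we get
\begin{equation}\label{Y'}
\tfrac12Y'\ge H+(M-3)I-2M-2E_0\ge MI-2M-C_0.
\end{equation}
We claim that, at all times,
\begin{equation}\label{YM}
Y\le C_1M,\qquad\mbox{where }C_1=8(C_0+3).
\end{equation}
Indeed, if $Y\ge C_1M$, then \eqref{YG} gives $I\ge Y/8\ge C_0+3$, whence $Y'>0$ and $M'\le-2$. The inequality $Y\ge C_1M$ then persists, and $M$ becomes negative, which is impossible.

Since $M'\le1$, integrating \eqref{Y'} and using \eqref{YM} yields $\int_s^{s+1}MI\le CM(s)$. As $MI\ge-MM'$, we obtain $M(s)^2-M(s+1)^2\le CM(s)$. So $M(s)-M(s+1)\le C$, and therefore
\begin{equation}\label{I}
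\int_s^{s+1}I\le C,\qquad|M(s)-M(s')|\le C(1+|s-s'|).
\end{equation}
Since $F(w)^{-1}=e^w$, Lemma \ref{morrey} is proved.

\medskip

\textbf{Step 2: Changing the center.} The first bound in \eqref{I} says that $\int_{\tau/e}^\tau P_\sigma e^{u(b-\sigma)}d\sigma\le C$ on $\R^N$, for $\tau\le b\le1$. For $\sigma\in[\tau/e,\tau]$, we have $P_{2\sigma}\le CP_\tau P_\sigma$ on nonnegative functions. Hence
\begin{equation}\label{tail}
\int_{\tau/e}^\tau P_{2\sigma}e^{u(b-\sigma)}d\sigma\le C,\qquad\mbox{that is,}\qquad\int_s^{s+1}\!\!\int e^we^{-|y|^2/8}dy\,ds'\le C.
\end{equation}
If $b=t+\tau\le1$, Duhamel's formula reads
\[
P_\tau u(t)=P_bu(0)+\int_\tau^bP_\sigma e^{u(b-\sigma)}d\sigma.
\]
We use $|\nabla P_\sigma g|\le C\sigma^{-1/2}P_{2\sigma}|g|$, and we sum \eqref{tail} over the intervals $[be^{-j-1},be^{-j}]$ which meet $[\tau,b]$. This gives $|\nabla P_\tau u(t)|\le C\tau^{-1/2}$. Consequently,
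\[
|\partial_\tau P_\tau u(t)|=|\mathop{\rm div}P_{\tau/2}\nabla P_{\tau/2}u(t)|\le C/\tau.
\]
We deduce that, for $z=(a,b)$ and $z'=(a',b')$,
\begin{equation}\label{center}
|M_z(s)-M_{z'}(s')|\le C(1+|a-a'|e^{s/2})\quad\mbox{if }|s-s'|\le1\mbox{ and }|b-b'|\le e^{-s}.
\end{equation}
Indeed, the two terms are averages of $u$ at two times. By \eqref{I}, we can move the later one back to the earlier time at a bounded cost, keeping its center fixed. We then apply the bounds on $\nabla P_\tau u$ and $\partial_\tau P_\tau u$.

\medskip

\textbf{Step 3: The level sets of $w$.} A pair $(z,s)$ is \emph{admissible} if $e^{-s}\le b/4$. A number $\Lambda>0$ is \emph{good} if there are an integer $L\ge1$ and $M_\Lambda>0$ such that
\[
\int_s^{s+L}I_z\le\Lambda L\quad\mbox{for every admissible pair with }M_z(s)\ge M_\Lambda.
\]
By \eqref{I}, all large numbers are good.

Let $\Lambda\ne1$ be good, and let $\delta\in(0,1)$. Consider an admissible pair $(z,s_0)$ with $M_0=M_z(s_0)$ large, depending on $\Lambda$ and $\delta$. On the set
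\[
\Omega=\{|y|\le\sqrt{M_0}\}\times[s_0,s_0+1],
\]
we use the measure $d\omega=\rho\,dy\,ds$. We claim that there are $C$ and $C_2$ such that
\begin{equation}\label{level}
\omega(\Omega\cap\{w>\lambda_k\})\le Ce^{-k},\qquad\lambda_k=-M_0+\Lambda k+C_2\sqrt{M_0},
\end{equation}
for every integer $k\ge0$ with $(\Lambda-1)k\le(1-\delta)M_0$.

Take $(y,s)\in\Omega$, and set $\tau=e^{-s}$, $\tau_0=e^{-s_0}$ and $z'=(x,t)=(a+y\sqrt\tau,b-\tau)$. The pair $(z',s')$ with $s'=s_0+\log2$ is admissible. By \eqref{center}, $M_{z'}(s')\ge M_0-C\sqrt{M_0}$. Now apply the definition of a good number on successive intervals of length $L$, together with $M'=1-I$ and \eqref{I}. We obtain
\[
M_{z'}(s'+k)\ge M_0-C\sqrt{M_0}-(\Lambda-1)k.
\]
The iteration is legitimate, since the right-hand side stays above $\delta M_0-C\sqrt{M_0}\ge M_\Lambda$. With $\sigma=\frac12\tau_0e^{-k}$, Duhamel's formula gives
\[
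u(x,t)=P_\sigma u(t-\sigma)(x)+g_k,\qquad g_k=\int_0^\sigma P_{\sigma'}e^{u(t-\sigma')}(x)\,d\sigma'\ge0.
\]
Hence, for a suitable $C_2$,
\[
w(y,s)=1-M_{z'}(s'+k)+\log(\tau/\sigma)+g_k\le\lambda_k-1+g_k.
\]
By the semigroup property and \eqref{I},
\[
\int_\Omega g_k\,d\omega\le\int_{\tau_0/e}^{\tau_0}\frac{d\tau}\tau\int_\tau^{\tau+\sigma}P_{\tau'}e^{u(b-\tau')}(a)\,d\tau'\le\frac{e\sigma}{\tau_0}\int_{s_0-1}^{s_0+1}I_z\le Ce^{-k}.
\]
Chebyshev's inequality yields \eqref{level}. Summing over the layers $\{\lambda_{j}<w\le\lambda_{j+1}\}$, we find, for the same values of $k$,
\begin{equation}\label{low}
\int_{\Omega\cap\{w\le\lambda_k\}}e^w\,d\omega\le Ce^{-M_0+C_2\sqrt{M_0}}\sum_{j=0}^ke^{(\Lambda-1)j}.
\end{equation}
Outside $\Omega$, estimate \eqref{tail} gives
\begin{equation}\label{far}
\int_{s_0}^{s_0+1}\!\!\int_{|y|>\sqrt{M_0}}e^w\,d\omega\le Ce^{-M_0/8}.
\end{equation}

\textbf{Step 4: Some $\Lambda<1$ is good.} We show that if $\Lambda>1$ is good, then so is every $\Lambda'>2(\Lambda-1)/\Lambda$.

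Fix $0<\gamma<1/(\Lambda-1)$, and choose $\delta$ so that $(1-\Lambda\delta)/(\Lambda-1)>\gamma$. Take the largest $k$ allowed in \eqref{level}. For large $M_0$, we have $\lambda_k\ge\gamma M_0$, and the right-hand side of \eqref{low} is at most $Ce^{-\delta M_0+C_2\sqrt{M_0}}$. With \eqref{far}, this shows that, up to $o(1)$, all the mass of $e^w$ lies in $\{w>\gamma M_0\}$. Since $we^w\ge-1$,
\[
\int_{s_0}^{s_0+1}H\ge\gamma M_0\int_{s_0}^{s_0+1}I-o(M_0)\quad\mbox{as }M_0\to\infty,
\]
uniformly over admissible pairs.

Fix an integer $L'\ge1$. On $[s_0,s_0+L']$, we have $M=M_0+O(L')$ by \eqref{I}, so the last estimate applies on each unit subinterval. We integrate the first inequality of \eqref{Y'} over $[s_0,s_0+L']$, use \eqref{YM}, and divide by $M_0$:
\[
(1+\gamma)\int_{s_0}^{s_0+L'}I\le2L'+\frac{C_1}2+o(1).
\]
Taking $L'$ large, we see that every $\Lambda'>2/(1+\gamma)$ is good. The claim follows by letting $\gamma\to1/(\Lambda-1)$.

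Starting from a large $\Lambda$, one application of the claim gives a good number in $(1,2)$. A second one gives a good number in $(0,1)$.

\medskip

\textbf{Step 5: Proof of Proposition \ref{harnack}.} For a good $\Lambda<1$, estimate \eqref{low} holds for all $k$, and the sum in it is bounded. With \eqref{far}, we get
\[
\int_s^{s+1}I_z\le Ce^{-M_z(s)/8}
\]
for admissible pairs with $M_z(s)$ large. In that case $M_z(s+1)\ge M_z(s)+\frac12$, and we can iterate. So there is $M_*$ such that $M_z(s)\ge M_*$ implies $\int_s^\infty I_z\le1$. If $b<1$, Duhamel's formula reads $u(z)-s=m_z(s)+\int_s^\infty I_z$. Therefore, for admissible pairs,
\begin{equation}\label{clear}
M_z(s)\ge M_*\quad\Longrightarrow\quad m_z(s)\le u(z)-s\le m_z(s)+1.
\end{equation}

Now let $z_0\in\R^N\times[\frac13,1)$ and $r^2=e^{-s}=\epsilon v(z_0)$, with $\epsilon A\le\frac1{20}$. By \eqref{jensen}, $m_{z_0}(s)\le\log\epsilon$. For $z\in Q_r(z_0)$, the pair $(z,s)$ is admissible, and $|m_z(s)-m_{z_0}(s)|\le C$ by \eqref{center}. If $\epsilon$ is small, \eqref{clear} applies to all these centers. Hence $|u(z)-u(z_0)|\le C+1$ in $Q_r(z_0)$, as required.\qed

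\subsection{The power case}

\textbf{Step 1: Proof of Lemma \ref{morrey}.} We recall the argument of \cite{GK87}. Equation \eqref{eqw} gives
\[
\frac12\frac d{ds}\int w^2\rho=-2E+\frac{p-1}{p+1}\int w^{p+1}\rho.
\]
Since $E$ is nonincreasing and $w$ is global in $s$, Jensen's inequality forces $\frac{p-1}{p+1}(\int w^2\rho)^{(p+1)/2}\le2E$. In particular, $E\ge0$. Integrating the identity and using \eqref{E0}, we get
\begin{equation}\label{gk}
\int_s^{s+1}\!\!\int(w^{p+1}+|\nabla w|^2)\rho\le CE(s)^{\frac2{p+1}}.
\end{equation}
As $F(w)^{-\nu/2}$ is a multiple of $w^{p+1}$, Lemma \ref{morrey} follows.

\medskip

\textbf{Step 2: Null sequences.} By a \emph{null sequence}, we mean positive solutions $U_k$ on $\R^N\times[-L_k,0]$, with $L_k\to\infty$, such that:\\
- each $U_k$ is bounded and satisfies \eqref{E0} for all centers and all scales;\\
- $U_k\to0$ in $L^1_{loc}(\{t<0\})$.\\
We will prove that a null sequence is locally bounded on $\{t\le0\}$. We pass to subsequences freely.

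By \eqref{gk}, for every $\tau>0$, for large $k$ and all $x_0$,
\begin{equation}\label{dens}
\int_{-e\tau}^{-\tau}\int_{B(x_0,\sqrt\tau)}(U_k^{p+1}+|\nabla U_k|^2)\le C\tau^{\frac{N+2-\nu}2}.
\end{equation}
So $U_k\to0$ in $L^2_{loc}(\{t<0\})$, and $|\nabla U_k|^2dx\,dt$ converges weakly to a measure $\mu$ on $\{t<0\}$. Testing the equation with $\zeta U_k$, for a cut-off $\zeta$, shows that $U_k^{p+1}dx\,dt$ has the same limit.

Fix a nonnegative $\chi\in C_c^\infty(0,1)$ of integral $1$. Note that $\frac12-\frac1{p+1}=\frac1\nu$, and that \eqref{dens} controls the Gaussian tails. The averaged energies $\int\chi(\sigma)E_z^k(s+\sigma)d\sigma$ therefore converge, locally uniformly in $z=(a,b)$ with $b\le0$, to
\[
\q E_z(s)=\frac1\nu\int\chi(-\log(b-t)-s)\,(b-t)^{\frac{\nu-N}2-1}\rho\Big(\frac{x-a}{\sqrt{b-t}}\Big)d\mu(x,t).
\]
This function is continuous in $z$ and nonincreasing in $s$. By \eqref{dens}, $\q E_z(s)-\q E_0(s)\to0$ as $s\to-\infty$. We set $\Theta(z)=\lim_{s\to+\infty}\q E_z(s)$.

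There is $\epsilon_0>0$ such that $U_k$ is bounded near $z$ whenever $\Theta(z)<\epsilon_0$. Indeed, in that case, $E^k_{z'}(s)\le\epsilon_0$ for $z'$ near $z$ and for all large $s$ and $k$. If $U_k$ were unbounded near $z$, the usual point-picking argument would provide $z_k$ close to $z$ such that $U_k(z_k)\to\infty$ and $U_k\le2U_k(z_k)$ on $Q_{r_k}(z_k)$, where $r_k=U_k(z_k)^{-(p-1)/2}$. By the interior H\"older estimate, $U_k\ge\frac12U_k(z_k)$ on $Q_{cr_k}(z_k)$, with $c=c(N,p)$. This contradicts \eqref{gk} at the center $z_k$ if $\epsilon_0$ is small.

Let $Z=\{\Theta\ge\epsilon_0\}$. Outside $Z$, $U_k\to0$ in $C^1_{loc}(\{t<0\})$, so $\mu$ is supported in $Z$.

\medskip

\textbf{Step 3: The set $Z$ is empty.} Assume otherwise, and let $\Theta_*\ge\epsilon_0$ be the infimum of $\Theta(z)$ over all null sequences and all $z\in Z$. Take null sequences and points $z_j$ with $\Theta(z_j)\to\Theta_*$. Rescale the $j$-th sequence around $z_j$, at a scale so small that $\q E_0(s)\le\Theta(z_j)+\frac1j$ for $s\ge-j$. A diagonal choice gives a null sequence for which $\q E_0\equiv\Theta_*$.

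For this sequence and any $z=(a,b)\in Z$,
\[
\Theta_*\le\Theta(z)\le\q E_z(s)\le\lim_{s'\to-\infty}\q E_0(s')=\Theta_*.
\]
So $\q E_z$ is constant, and $D^k_z\to0$ in $L^1_{loc}(\R)$. In the original variables, this means that
\[
(x-a)\cdot\nabla U_k+2(t-b)\partial_tU_k\to0\quad\mbox{in }L^2_{loc}(\{t<b\}).
\]
We subtract the same relation for $z=0$. If $\q W$ is the linear span of $Z$ in $\R^{N+1}$, we find $b_0\le0$ such that
\begin{equation}\label{inv}
a\cdot\nabla U_k+2b\,\partial_tU_k\to0\quad\mbox{in }L^2_{loc}(\{t<b_0\}),\quad\mbox{for all }(a,b)\in\q W.
\end{equation}
The space $\q W$ contains $(0,1)$. Otherwise, $|t|\le C|x|$ on the support of $\mu$, and \eqref{dens} would give $\q E_0(s)\to0$ as $s\to-\infty$. So $\q W=\Pi\times\R$ for some subspace $\Pi$ of $\R^N$.

Let $x^\perp$ be the component of $x$ orthogonal to $\Pi$. Since $\q E_0\equiv\Theta_*>0$, there is $\zeta\in C_c^\infty(\{t<b_0\})$ with $\int\zeta\,d\mu>0$. We multiply the equation by $\xi\cdot\nabla U_k$, where $\xi=\zeta x^\perp$, and integrate in space and time:
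\[
\int\partial_tU_k\;\xi\cdot\nabla U_k=\int\Big(\frac{|\nabla U_k|^2}2-\frac{U_k^{p+1}}{p+1}\Big)\mathop{\rm div}\xi-\sum_{i,j}\int\partial_i\xi_j\,\partial_iU_k\,\partial_jU_k.
\]
By \eqref{inv}, the left-hand side tends to $0$, and so do the derivatives of $U_k$ along $\Pi$ in $L^2_{loc}$. The terms containing $\nabla\zeta$ disappear in the limit, because $x^\perp=0$ on the support of $\mu$. What remains is
\[
\Big(\frac{N-\dim\Pi}\nu-1\Big)\int\zeta\,d\mu=0.
\]
Hence $\nu$ is an integer, which contradicts \eqref{cond}.

\medskip

\textbf{Step 4: Proof of Proposition \ref{harnack}.} Given a solution, a point $z_0$ as in the statement and an integer $k$, let $U$ be the rescaling of $u$ around $z_0$ at the scale $(v(z_0)/k)^{1/2}$. Then $U(0,0)=\Psi(k)$. We claim that, for some large $k$ depending only on $N$, $p$ and $A$, we always have $U\le k$ on $Q_1(0)$.

If not, we obtain a sequence $U_k$ which is unbounded on $Q_1(0)$. By \eqref{jensen}, $P_{-t}U_k(t)(0)\le\Psi(k)\to0$ for each $t<0$. Since $U_k>0$, this is a null sequence, in contradiction with Steps 2 and 3.

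With $k$ now fixed, the interior H\"older estimate gives $\frac12\Psi(k)\le U\le k$ on a smaller cylinder of fixed size. Scaling back, we obtain Proposition \ref{harnack}.\qed

\end{document}
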